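\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{Multilevel computation of homogenised coefficients\\ of random media at subpolynomial cost}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the cost of computing the homogenised matrix of a random medium whose law is known. The media are the random conductance model on $\ZZ^d$ and random checkerboards in $\RR^d$, with independent, uniformly elliptic coefficients of arbitrary contrast. Existing methods need about $\eps^{-2}$ operations to reach accuracy $\eps$. This is optimal among methods that only inspect samples, and variance reduction based on the law has not lowered the exponent. We give a deterministic algorithm whose cost grows more slowly than any power of $1/\eps$. It computes $\ell$ digits in $\exp(O(\ell^{1-1/(2d+1)}\log^2\ell))$ operations. On the lattice, the same bound holds for the limiting variance of the effective conductivity. The algorithm describes the coefficient on each level of a multilevel hierarchy by a level dependent truncation, and links consecutive levels by an exact identity.
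\end{abstract}

\noindent{\bf Keywords:} PDEs with random coefficients, stochastic homogenisation, random conductance model, random checkerboard, multilevel methods, level dependent truncation, computational complexity.

\section{Introduction}

Elliptic equations with a rapidly varying random coefficient are a standard model for flow in porous rock and for conduction in composites. On large scales such a medium behaves like a uniform one \cite{pv}, described by a constant matrix $\bar a$, the homogenised matrix. Apart from special cases, such as laminates and self--dual planar media \cite{dykhne}, there is no formula for $\bar a$, and it has to be computed.

The usual approach is of Monte Carlo type. One draws a sample of the medium on a cube of side $L$ and solves a cell problem. For independent conductances, Gloria, Neukamm and Otto \cite{gno} showed that the random error is of order $L^{-d/2}$. With a fast solver, accuracy $\eps$ therefore costs about $\eps^{-2}$ operations. The multiscale methods of Mourrat \cite{mourrat} and of Hannukainen, Mourrat and Stoppels \cite{hms} essentially attain this cost, and multilevel Monte Carlo \cite{heinrich,giles} was applied to the problem in \cite{ekl}. Mourrat also proved that order $\eps^{-2}$ operations are necessary for any algorithm that learns about the medium only by inspecting a realisation.

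In most simulations, however, the law of the medium is known, and much work has gone into exploiting it. Antithetic variables and control variates are surveyed in \cite{bll}. The selection of representative samples was proposed in \cite{llm} and analysed by Fischer \cite{fischer}. These techniques can reduce the variance by a large factor, but the bounds proved for them have the same order in $L$. Expansions in the contrast \cite{bergman,gp} or in the density of defects \cite{dg} avoid sampling. At fixed contrast, the former need of order $\log(1/\eps)$ terms, and the $k$th term is a sum over all patterns of coincidence among $k$ points. The number of such patterns exceeds every power of $1/\eps$. As far as we know, it has been open whether knowledge of the law can lower the exponent $2$ at arbitrary contrast. (For the analogous barrier in the computation of partition functions, see \cite{cclz}.)

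In this paper, we show that the exponent can be lowered to zero. For any fixed dimension and contrast, $\bar a$ can be computed deterministically in $\eps^{-o(1)}$ operations. For example, $\ell$ digits of the effective conductivity of a three--dimensional random checkerboard cost $\exp(O(\ell^{6/7}\log^2\ell))$ operations, instead of $\exp(\Theta(\ell))$.

Our method resembles in one respect that of Teckentrup, Scheichl, Giles and Ullmann \cite[\S4]{tsgu}. Each level of a multilevel method may work with its own truncation of the random coefficient, and no bias results as long as the levels are tied together by an exact identity. In \cite{tsgu}, the truncation is that of a Karhunen--Lo\`eve expansion and the identity is a telescoping sum. Here, a level sees the coefficient only through finitely many local averages, on cells whose size is tied to that level, and the identity is a resolvent formula. These descriptions are small enough that their moments can be tabulated, so no sampling is needed.

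Several ingredients are borrowed. The levels come from the preconditioner of Bramble, Pasciak and Xu \cite{bpx}, and the use of analytic continuation goes back to \cite{bergman,gp}. Representing distant interactions by local polynomials is the principle of the fast multipole method \cite{gr}. Cutting space where a path is sparse is the shifting technique of Baker \cite{baker}, which Zbarsky \cite{zbarsky} used to count self--avoiding walks in subexponential time. The paths that arise here make jumps of all lengths, and every cut may be crossed by almost all of their steps. The main work is to handle this.

The paper is organised as follows. In \S\ref{sec:back}, we describe the two models, state the main result and recall the preconditioner. In \S\ref{sec:func}, we reduce the problem to finitely many coefficients of a power series. In \S\ref{sec:level}, we compute these coefficients exactly and complete the proof of the main result. The estimate of the finite volume and finite element errors is postponed to \S\ref{sec:reg}.

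Throughout, the dimension $d\ge2$ and the ellipticity constant $\lambda$ are fixed. The letter $C$, and the constants hidden in $\lesssim$ and $O(\cdot)$, depend only on $d$ and $\lambda$. We write $[z^n]F$ for the coefficient of the monomial $z^n$ in a power series $F$.

\section{Background}\label{sec:back}

\subsection{Problem setting and approximation errors}

We consider the operator $-\nabla\cdot(a\nabla)$, where $a=a(\omega,x)$ takes values in the symmetric $d\times d$ matrices. Let $E_1,\dots,E_q$ be the standard basis of these matrices, $q=d(d+1)/2$, and write $a=\sum_\tau a_\tau E_\tau$. We make the following assumptions:
\begin{itemize}
\item[{\bf A1.}] $a$ is constant on each unit cube $y+[0,1)^d$, $y\in\ZZ^d$, and its values on different cubes are independent and identically distributed.
\item[{\bf A2.}] $\lambda I\le a\le I$ almost surely, for some $\lambda\in(0,1)$.
\item[{\bf A3.}] The moments $m(\mathbf j):=\EE\big[\prod_\tau a_\tau(0)^{j_\tau}\big]$, $\mathbf j\in\mathbb N_0^q$, are available as input.
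\end{itemize}
Only moments of order $O(\log(1/\eps))$ will be used. Cost is measured in arithmetic operations; bit operations are discussed in Remark \ref{rem:bits}.

We treat two models at once. In the \emph{checkerboard model}, $\nabla$ is the usual gradient on $\RR^d$. In the \emph{lattice model}, $a$ is diagonal with i.i.d.\ diagonal entries (the conductances), $u$ is a function on $\ZZ^d$, and
\[
\nabla u(x):=\big(u(\lfloor x\rfloor+e_i)-u(\lfloor x\rfloor)\big)_{i=1}^d,\qquad x\in\RR^d .
\]
So in both models $\nabla u$ is a vector field on $\RR^d$. We denote the homogenised matrix by $\bar a$ and fix a rational vector $\xi$ with $|\xi|\le1$. By polarisation, it suffices to compute $\xi\cdot\bar a\xi$.

Let $L=2^{S+2}$ with $S\in\mathbb N_0$, let $\TT=(\RR/L\ZZ)^d$, and regard the restriction of $a$ to $[0,L)^d$ as a coefficient on $\TT$. With $\langle F,F'\rangle:=\int_\TT F\cdot F'$, the energy of the periodic cell problem is
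\begin{equation}\label{AL}
A_L:=L^{-d}\min_{u}\ \langle\xi+\nabla u,\,a(\xi+\nabla u)\rangle\in[0,1],
\end{equation}
where $u$ ranges over periodic functions. For an integer $s\le S$ and a node $y\in 2^s\ZZ^d/L\ZZ^d$, let
\[
\varphi_{s,y}(x):=\prod_{i=1}^d\big(1-2^{-s}\,\mathrm{dist}(x_i,y_i)\big)_+
\]
be the multilinear hat function on level $s$. Fix a mesh width $h=2^{s_0}\le1$, let $V_h$ be the span of the hat functions on level $s_0$, and let $A_{L,h}$ be given by \eqref{AL} with the minimum taken over $V_h$. In the lattice model we always take $h=1$, so that $A_{L,h}=A_L$.

\begin{theorem}\label{thm:err}
Let Assumptions A1--A2 hold. There is $\sigma=\sigma(d,\lambda)>0$ such that
\[
\big|\EE[A_{L,h}]-\xi\cdot\bar a\xi\big|\lesssim L^{-\sigma}+h^\sigma .
\]
In the lattice model the term $h^\sigma$ is absent.
\end{theorem}

This follows from known results in quantitative homogenisation. The details are given in \S\ref{sec:reg}. Any algebraic rate is sufficient for us, because the cost will depend only logarithmically on $L$ and $h$.

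\subsection{The cost of computing the homogenised matrix}

The following is our main result.

\begin{theorem}\label{thm:main}
Let Assumptions A1--A3 hold. In both models, there is a deterministic algorithm which, given $\eps<e^{-2}$, computes every entry of $\bar a$ with error at most $\eps$ in at most
\begin{equation}\label{cost}
\ex(\eps):=\exp\Big(C\,\ell^{\,1-\frac1{2d+1}}\log^2\ell\Big),\qquad \ell:=\log(1/\eps),
\end{equation}
operations. In particular, the cost is $o(\eps^{-\delta})$ for every $\delta>0$.
\end{theorem}

This does not contradict the lower bound in \cite{mourrat}, since the algorithm reads the moments of the law and never looks at a sample.

The method also applies to the size of the fluctuations. In the lattice model, Duerinckx, Gloria and Otto \cite{dgo} showed that $L^d\,\VV[A_L]$ converges to a component $Q$ of the fluctuation tensor, with
\begin{equation}\label{eq:dgo}
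\big|L^d\,\VV[A_L]-Q\big|\lesssim L^{-d/2}\log^{d/2}L .
\end{equation}
Their sampling scheme for $Q$ uses about $\eps^{-2}$ cell problems with about $\eps^{-2}$ unknowns each.

\begin{corollary}\label{cor:Q}
In the lattice model, $Q$ can be computed deterministically with error at most $\eps$ at a cost of the form \eqref{cost}.
\end{corollary}

\subsection{The multilevel preconditioner}

For a coefficient vector $v=(v_{s,y})$, $s_0\le s\le S$, set
\[
Bv:=\sum_{s=s_0}^S\sum_y 2^{s(2-d)/2}\,v_{s,y}\,\nabla\varphi_{s,y}.
\]
The range of $B$ is $\nabla V_h$. We will use the optimality of the preconditioner of \cite{bpx}, see \cite{dk,oswald}, in the following form. There are constants $0<\vartheta\le\Theta$, depending only on $d$, such that
\begin{equation}\label{bpx}
\vartheta\min_{Bv=F}|v|^2\ \le\ \langle F,F\rangle\ \le\ \Theta\min_{Bv=F}|v|^2,\qquad\text{for all } F\in\nabla V_h .
\end{equation}
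This is the usual multilevel norm equivalence in $H^1$, taken modulo constants and rescaled to $\TT$. It carries over to the lattice model, because the discrete and the continuous Dirichlet energies of a function in $V_1$ agree up to a factor $3^{d-1}$. We take $\Theta$ to be an integer. By \eqref{bpx}, the non--zero eigenvalues of $B^*B$ lie in $[\vartheta,\Theta]$.

With $(F\otimes F')F'':=F\,\langle F',F''\rangle$, we define
\[
K_s:=2^{s(2-d)}\sum_y\nabla\varphi_{s,y}\otimes\nabla\varphi_{s,y},\qquad K_{\le t}:=\sum_{s=s_0}^tK_s,\qquad K:=K_{\le S}=BB^* .
\]
Note that $K_{\le s_0-1}=0$, and that $K_{\le t}$ commutes with translations by $2^t\ZZ^d$.

\section{The energy as an output functional}\label{sec:func}

We first express $A_{L,h}$ through the power series
\[
g(z):=\big\langle\xi,\ za\,(I-zKa)^{-1}\xi\big\rangle=\sum_{j\ge1}z^j\,\big\langle\xi,\ a(Ka)^{j-1}\xi\big\rangle .
\]
Its $j$th coefficient is a polynomial of degree $j$ in the values of $a$.

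\begin{proposition}\label{prop:series}
Let $\theta:=\lambda\vartheta/\Theta$, $r\in\{1,2\}$ and $N\in\mathbb N$. Then, almost surely,
\[
\Big|A_{L,h}^r-L^{-dr}\sum_{j=0}^N\binom Nj(-\Theta)^{-j}\,[z^{j+r}]\,g^r\Big|\ \lesssim\ (1+\theta/2)^{-N}.
\]
\end{proposition}

\begin{proof}
Put $M:=B^*aB$ and $b:=B^*a\xi$. The range of $B^*$ contains $b$ and is invariant under $M$. By A2 and \eqref{bpx}, the spectrum of $M$ on this space lies in $[\lambda\vartheta,\Theta]$, and $|b|^2\le\Theta L^d$. All inverses below are taken on this space. Minimising $\langle\xi+Bv,a(\xi+Bv)\rangle$ over $v$ gives
\[
L^dA_{L,h}=\langle\xi,a\xi\rangle-b^\top M^{-1}b .
\]
On the other hand, $f(z):=L^{-d}g(z)/z$ satisfies $L^df(z)=\langle\xi,a\xi\rangle+z\,b^\top(I-zM)^{-1}b$. We substitute $z(w):=-w/(\Theta(1-w))$ and obtain
\[
\Phi(w):=f(z(w))=L^{-d}\Big(\langle\xi,a\xi\rangle-\frac w\Theta\,b^\top\big(I-w(I-M/\Theta)\big)^{-1}b\Big).
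\]
For $|w|\le1+\theta/2$ we have $|w|\,\|I-M/\Theta\|\le1-\theta/2$. Hence $\Phi$ is analytic on this disc, $|\Phi|\le1+3/\theta$ there, and $\Phi(1)=A_{L,h}$. By Cauchy's estimates, the Taylor polynomial of $\Phi^r$ of degree $N$, evaluated at $w=1$, differs from $A_{L,h}^r$ by $O((1+\theta/2)^{-N})$.

It remains to identify this polynomial. The coefficients of $w^0,\dots,w^N$ in $z(w)^j$ add up to
\[
[w^N]\,\frac{z(w)^j}{1-w}=\binom Nj(-\Theta)^{-j},
\]
and $[z^j]f^r=L^{-dr}[z^{j+r}]g^r$.
\end{proof}

So we need the expected values of $O(\log(1/\eps))$ coefficients. They can be computed in time that is subexponential in their order.

\begin{theorem}\label{thm:exact}
Let Assumptions A1--A3 hold, and let $k\ge2$ and $r\in\{1,2\}$. The numbers $\EE\big[[z^j]g^r\big]$, $j\le k$, can be computed exactly in
\[
\log(L/h)\,\exp\Big(Ck^{1-\frac1{2d+1}}\log^2k\Big)
\]
operations, using only moments of order at most $k$.
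\end{theorem}

\section{Level dependent truncations of the coefficient}\label{sec:level}

In this section we prove Theorem \ref{thm:exact}, with $k$ fixed throughout. A coefficient of $g$ is an integral over paths with at most $k$ points, which carry the factors $a$ and are joined by the kernel $K$. We record only how many points lie in each of a few cells, and not the order in which they are visited. On each level, we cut space through thin slabs that contain few points. Only the points in these slabs are located more accurately.

\subsection{Cells, channels and response matrices}

A \emph{cell} is a half--open dyadic cube $c\subset[0,L)^d$. We denote its side by $|c|$ and its lower corner by $x^c$. Put $\hat x:=x$ in the checkerboard model and $\hat x:=\lfloor x\rfloor$ in the lattice model. The \emph{channels} of $c$ are the $d2^d$ vector fields
\[
p_\alpha(x):=\one_c(x)\,e_i\prod_{l\in J}(\hat x_l-\hat x^c_l),\qquad\alpha=(c,i,J),\quad 1\le i\le d,\quad J\subset\{1,\dots,d\}.
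\]
They need not be linearly independent. Since hat functions are piecewise multilinear, the following properties hold in both models, with explicit rational coefficients.
\begin{itemize}
\item[{\bf P1.}] The restriction of a channel of $c$ to a cell $c'\subset c$ is a linear combination of the channels of $c'$.
\item[{\bf P2.}] If $|c|\le2^s$, then $\one_c\nabla\varphi_{s,y}$ is a linear combination of the channels of $c$.
\item[{\bf P3.}] $\nabla\varphi_{s,y}$ vanishes outside $y+[-2^s,2^s)^d$.
\end{itemize}

Let $\CC$ be a finite family of disjoint cells, let $\one_\CC$ be the indicator of their union, and let $P$ be the operator whose columns are their channels. With formal variables $z_{c,\tau}$, we set
\[
\fa:=\sum_{c\in\CC}\sum_\tau z_{c,\tau}\,a^c_\tau\,\one_c\,E_\tau,\qquad\text{where}\quad a_\tau^c:=\begin{cases}a_\tau,&\text{if }|c|\ge1,\\ 1,&\text{if }|c|<1.\end{cases}
\]
Cells smaller than a unit cube thus carry no randomness. It is averaged out when they are created, see Lemma \ref{lem:refine}. For a deterministic operator $K'$, we define the \emph{response matrix}
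\[
G(\CC,K'):=P^*\,\fa\,(I-K'\fa)^{-1}P .
\]
Its entries are formal power series in the $z_{c,\tau}$, with random coefficients and no constant term. The next identity plays the role of the telescoping sum.

\begin{lemma}\label{lem:dyson}
Suppose that $\one_\CC(K'-K'')\one_\CC=P\kappa P^*$ for some matrix $\kappa$, and let $Y:=G(\CC,K'')$. Then
\[
G(\CC,K')=\sum_{i\ge0}Y(\kappa Y)^i .
\]
\end{lemma}

\begin{proof}
The series $X':=\fa(I-K'\fa)^{-1}$ and $X'':=\fa(I-K''\fa)^{-1}$ satisfy $X'=X''+X''(K'-K'')X'$. Both are unchanged by multiplication with $\one_\CC$ on either side. Hence $G(\CC,K')=Y+Y\kappa\,G(\CC,K')$, and we iterate.
\end{proof}

A \emph{configuration} is a family $n=(n_{c,\tau})$ of non--negative integers with total sum at most $k$. We call $n_c:=\sum_\tau n_{c,\tau}$ the \emph{mass} of $c$, and we require the set $\CC(n)$ of \emph{occupied} cells, those with $n_c>0$, to be a disjoint family. We write $G(n,K'):=G(\CC(n),K')$ and $z^n:=\prod z_{c,\tau}^{n_{c,\tau}}$.

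For a matrix $Y$ indexed by channels and a matrix $\nu$ of non--negative integers, put $Y^\nu:=\prod_{\alpha,\beta}Y_{\alpha\beta}^{\nu_{\alpha\beta}}$. We say that $\nu$ is \emph{compatible} with $n$ if, for every cell $c$,
\begin{equation}\label{compat}
\sum_{\alpha\text{ of }c}\ \sum_\beta\nu_{\alpha\beta}\le n_c\qquad\text{and}\qquad\sum_{\beta\text{ of }c}\ \sum_\alpha\nu_{\alpha\beta}\le n_c .
\end{equation}
Every monomial in $G_{\alpha\beta}$ has positive mass on the cell of $\alpha$ and on the cell of $\beta$. Therefore $[z^n]\,G(n,K')^\nu=0$ unless $\nu$ is compatible with $n$. The quantities that we tabulate are
\[
W_t(n,\nu):=\EE\Big[[z^n]\,G(n,K_{\le t})^\nu\Big],\qquad s_0-1\le t\le S .
\]

Now let $\CC'$ be obtained from $\CC(n)$ by dividing each cell into cells of equal size, where the size may depend on the cell. We write $n'\succ n$ if $n'$ is supported on $\CC'$ and $\sum_{c'\subset c}n'_{c',\tau}=n_{c,\tau}$ for all $c\in\CC(n)$ and all $\tau$. By P1, the channels of $\CC(n)$, restricted to the cells of $\CC(n')$, are the columns of $P'T$. Here $P'$ contains the channels of $\CC(n')$ and $T=T(n')$ is an explicit matrix. A unit cube is \emph{newly divided} if it lies in a cell of $\CC(n)$ but in no cell of $\CC'$. We set
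\[
\rho(n'):=\prod_{U\text{ newly divided}}m\big(n'(U)\big),\qquad\text{where}\quad n'(U):=\Big(\sum_{c'\subset U}n'_{c',\tau}\Big)_\tau .
\]

\begin{lemma}\label{lem:refine}
For every deterministic operator $K'$ and every $\nu$,
\[
\EE\Big[[z^n]\,G(n,K')^\nu\Big]=\sum_{n'\succ n}\rho(n')\,\EE\Big[[z^{n'}]\,\big(T^\top G(n',K')\,T\big)^\nu\Big].
\]
\end{lemma}

\begin{proof}
In the definition of $G(n,K')$, give each subcell $c'\in\CC'$ its own variables $z_{c',\tau}$, but keep the factors $a_\tau^c$ of its parent $c$. Call the resulting matrix $\tilde G$. Identifying $z_{c',\tau}$ with $z_{c,\tau}$ returns $G(n,K')$, so
\[
[z^n]\,G(n,K')^\nu=\sum_{n'\succ n}[z^{n'}]\,\tilde G^\nu .
\]
In the term belonging to $n'$, we may set the variables of all unoccupied subcells to zero. Then $\tilde G$ is obtained from $T^\top G(n',K')T$ by substituting $a_\tau(U)z_{c',\tau}$ for $z_{c',\tau}$, whenever $c'$ lies in a newly divided cube $U$. This multiplies the coefficient of $z^{n'}$ by $\prod_U\prod_\tau a_\tau(U)^{n'(U)_\tau}$.

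The matrix $G(n',K')$ depends only on the values of $a$ in occupied cells of side at least $1$, and these are disjoint from the newly divided cubes. The claim follows from A1.
\end{proof}

\subsection{Passing from one level to the next}\label{sec:step}

Let $R$ be the smallest power of two with $R\ge\max\{4,k^{1/(2d+1)}\}$, and let $D$ be the smallest integer with $2^D>k$. On level $t$, the coarsest and the finest cells have sides
\[
H_t:=2^t/R\qquad\text{and}\qquad\eta_t:=2^{-D}H_t .
\]

\begin{definition}
A configuration is \emph{admissible on level $t$} if
\begin{itemize}
\item[{\bf C1.}] its occupied cells lie in $[0,2^{t+2})^d$ and have sides in $[\eta_t,H_t]$;
\item[{\bf C2.}] for $1\le j\le D$, its cells of side at most $2^{-j}H_t$ have total mass at most $(D+1-j)\,4dk/R$.
\end{itemize}
\end{definition}

Let $s_0\le t\le S$ and let $n$ be admissible on level $t$. We decompose $n$ in three steps.

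\medskip\noindent\emph{Step 1: selection of slabs.} For each direction $i$ and each dyadic interval $I$ of length $2^t$, divide $\{x\in\TT:x_i\in I\}$ into $R/4$ parallel slabs of width $4H_t$. By C1, every occupied cell lies in a single slab for each direction. Among the $R/4$ slabs, select the first one of least mass. The selected slabs have total mass at most $4k/R$ in each direction, and hence at most $4dk/R$ altogether.

\medskip\noindent\emph{Step 2: refinement.} Divide every occupied cell in a selected slab into cells of side $\eta_t$. Divide every other occupied cell of side $H_t$ into cells of side $H_{t-1}$, and leave the remaining cells unchanged. This defines $\CC'$. We fix some $n'\succ n$.

\medskip\noindent\emph{Step 3: cutting.} The second quarter of a selected slab consists of $2^D>k$ layers of width $\eta_t$, parallel to the slab. Each cell of $\CC(n')$ meets at most one of these layers, and there are at most $k$ such cells. So some layer meets no cell of $\CC(n')$. Remove the first such layer from each selected slab. The rest of $\TT$ falls into boxes. We call the non--zero restrictions $n'_1,\dots,n'_p$ of $n'$ to these boxes the \emph{pieces} of $n'$.

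\begin{lemma}\label{lem:adm}
The occupied cells of $n'$ have sides in $[\eta_t,H_{t-1}]$, and $n'$ satisfies C2 on level $t-1$. After a translation by an element of $2^t\ZZ^d$, each piece is admissible on level $t-1$.
\end{lemma}

\begin{proof}
The statement on the sides is clear from Step 2. Let $1\le j\le D$. A cell of $\CC(n')$ with side at most $2^{-j}H_{t-1}=2^{-j-1}H_t$ either lies in a selected slab or is an unchanged cell of $\CC(n)$. Cells of the first kind have mass at most $4dk/R$. Cells of the second kind have mass at most $(D-j)\,4dk/R$; this follows from C2 if $j<D$, and from C1 if $j=D$. Adding the two bounds gives C2 on level $t-1$, for $n'$ and therefore for its pieces.

In each direction, a layer was removed from every dyadic interval of length $2^t$. Each side of a box therefore lies in the union of two adjacent such intervals. A translate of the box by an element of $2^t\ZZ^d$ lies in $[0,2^{t+1})^d$, which gives C1.
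\end{proof}

The purpose of the cuts is that different pieces interact only through their channels.

\begin{lemma}\label{lem:sep}
Let $c$ and $c'$ be occupied cells of different pieces. If $\nabla\varphi_{s,y}$ vanishes identically on neither of them, then $|c|,|c'|\le2^s$.
\end{lemma}

\begin{proof}
By P3, there are points $x\in c$ and $x'\in c'$ in $y+[-2^s,2^s)^d$. They lie in different boxes. So for some $i$, the arc from $x_i$ to $x_i'$ inside $[y_i-2^s,y_i+2^s)$ passes through the whole of a removed layer. This arc has length less than $2^{s+1}$.

If $c$ lies in the slab of that layer, then $|c|=\eta_t$, which is the width of the layer. Otherwise $x$ lies outside the slab. Since the layer is in the second quarter of the slab, the arc then has length at least $H_t\ge|c|$. In both cases $|c|<2^{s+1}$, and so $|c|\le2^s$. The same argument applies to $c'$.
\end{proof}

Let $\one_j$ be the indicator of the occupied cells of the $j$th piece, and put $K'':=\sum_j\one_jK_{\le t-1}\one_j$. Then
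\[
\one_{\CC(n')}\,(K_{\le t}-K'')\,\one_{\CC(n')}=\one_{\CC(n')}K_t\one_{\CC(n')}+\sum_{j\ne j'}\one_jK_{\le t-1}\one_{j'} .
\]
All cells have side at most $2^t$, so P2 applies to the first term. By Lemma \ref{lem:sep}, P2 also applies to every hat function that contributes to the second term. Hence the right hand side equals $P'\kappa P'^*$ for an explicit matrix $\kappa$. Only hat functions with $\eta_t\le2^s\le2^t$ contribute, so $\kappa$ can be assembled in $k^{O(1)}$ operations.

Let $Y$ be a block diagonal matrix of indeterminates, with one block for the channels of each piece. We define numbers $\gamma(\nu')$, depending on $t$, $n$, $n'$ and $\nu$, by
\begin{equation}\label{gamma}
\Big(T^\top\sum_{i=0}^{k-1}Y(\kappa Y)^i\;T\Big)^{\nu}=\sum_{\nu'}\gamma(\nu')\,Y^{\nu'},
\end{equation}
and we denote the $j$th block of $\nu'$ by $\nu'_j$.

\begin{proposition}\label{prop:rec}
For every $n$ that is admissible on level $t\ge s_0$, and every $\nu$,
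\begin{equation}\label{rec}
W_t(n,\nu)=\sum_{n'\succ n}\rho(n')\sum_{\nu'\text{ compatible with }n'}\gamma(\nu')\prod_{j}W_{t-1}(n'_j,\nu'_j).
\end{equation}
Each factor $W_{t-1}(n_j',\nu_j')$ is unchanged by the translation in Lemma \ref{lem:adm}.
\end{proposition}

\begin{proof}
We apply Lemma \ref{lem:refine} with $K'=K_{\le t}$, and then Lemma \ref{lem:dyson} for each $n'$. The matrix $G(n',K'')$ is block diagonal with blocks $G(n_j',K_{\le t-1})$, and we substitute it for $Y$. Incompatible monomials do not contribute to the coefficient of $z^{n'}$. This includes all monomials of degree greater than $k$, so the series of Lemma \ref{lem:dyson} may be truncated as in \eqref{gamma}.

Different blocks involve different formal variables, so the coefficient of $z^{n'}$ in $Y^{\nu'}$ is the product of the coefficients for the pieces. Different blocks also depend on the values of $a$ on disjoint sets of unit cubes, so the expectation factorises by A1. This proves \eqref{rec}.

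A translation by $2^t\ZZ^d$ commutes with $K_{\le t-1}$ and maps the cells and channels of a piece to cells and channels. If $t\ge0$, it preserves the law of $a$. If $t<0$, all cells have side less than $1$ and nothing is random. (The second case does not occur in the lattice model, where $s_0=0$.)
\end{proof}

\subsection{Complexity}

By C2, the mass outside the coarsest cells is at most $k_*:=4dDk/R$. This is what keeps the tables small.

\begin{lemma}\label{lem:count}
Let $H\in\{H_t,H_{t-1}\}$. Consider the configurations $n$ in $[0,2^{t+2})^d$ whose occupied cells have sides in $[\eta_t,H]$, and which have mass at most $k_*$ on cells of side less than $H$. The number of pairs $(n,\nu)$ with $\nu$ compatible with $n$ is at most
\[
\mathcal N:=\exp\Big(Ck^{1-\frac1{2d+1}}\log^2k\Big),
\]
and these pairs can be listed in $\mathcal N^{O(1)}$ operations.
\end{lemma}

\begin{proof}
Call a cell coarse if it has side $H$, and fine otherwise. There are at most $(8R)^d$ possible coarse cells and $k^{O(1)}$ possible fine cells.

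All entries of $n$ and $\nu$ are at most $k$. So there are $(k+1)^{O(R^{2d})}$ choices for the entries of $n$ on coarse cells and the entries of $\nu$ between two coarse cells. The other entries of $n$ add up to at most $k_*$. By \eqref{compat}, the other entries of $\nu$ add up to at most $2k_*$. Together they form a multiset of at most $3k_*$ elements from a set of size $k^{O(1)}$.

The logarithm of the number of pairs is therefore $O((R^{2d}+k_*)\log k)$. The bound follows since $R$ is of order $k^{1/(2d+1)}$ and $D=O(\log k)$. Running through these encodings lists the pairs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
For $t=s_0-1,\dots,S$ in turn, we tabulate $W_t(n,\nu)$ for all admissible $n$ and all compatible $\nu$. By Lemma \ref{lem:count}, each table has at most $\mathcal N$ entries.

On level $s_0-1$, the kernel vanishes and all cells have side less than $1$. The response matrix is then $P^*\fa P$, whose entries are explicit deterministic linear forms. The variables of different cells are disjoint, and each cell has only $q$ of them. So each table entry costs $k^{O(1)}$ operations.

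On the higher levels we use \eqref{rec}. By Lemma \ref{lem:adm}, all factors on its right hand side are in the previous table. By Lemmas \ref{lem:adm} and \ref{lem:count}, there are at most $\mathcal N$ pairs $(n',\nu')$. For each $n'$, we need the coefficients in \eqref{gamma} only for compatible $\nu'$. Any multiple of an incompatible monomial is incompatible, so we may discard such monomials after every multiplication. All polynomials then have at most $\mathcal N$ terms. The matrices have size $O(k)$ and $\nu$ has total degree at most $k$, so \eqref{gamma} takes $k^{O(1)}$ additions and multiplications of polynomials. Altogether, each level costs $\mathcal N^{O(1)}$ operations, and there are $O(\log(L/h))$ levels.

Finally, let $\CC$ consist of the single cell $[0,L)^d$. If we set all its variables equal to $z$, then $\fa=za$. The constant field $\xi$ is a combination of its channels, so $g$ is an explicit linear combination of entries of $G(\CC,K)$. Hence $\EE[[z^j]g^r]$ is an explicit linear combination of $k^{O(1)}$ numbers $W_S(n,\nu)$, with $n$ supported on this one cell. We apply Lemma \ref{lem:refine} once more, dividing the cell into cells of side $H_S$. Every $n'\succ n$ is then admissible on level $S$. Expanding $(T^\top G(n',K)T)^\nu$ as above expresses the required numbers through the last table, at a further cost of $\mathcal N^{O(1)}$.
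\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:Q}]
By Theorem \ref{thm:err}, we can choose $L$ and $h$ with $\log(L/h)\lesssim\ell$ such that $|\EE[A_{L,h}]-\xi\cdot\bar a\xi|\le\eps/2$. By Proposition \ref{prop:series} with $r=1$ and a suitable $N\lesssim\ell$, the value $\EE[A_{L,h}]$ is within $\eps/2$ of an explicit combination of the numbers in Theorem \ref{thm:exact}, with $k=N+1$. The cost is of the form \eqref{cost}. The entries of $\bar a$ are obtained from $\xi=e_i$ and $\xi=(e_i+e_j)/2$, after dividing $\eps$ by a constant.

For the corollary, choose $L$ with $\log L\lesssim\ell$ such that the left hand side of \eqref{eq:dgo} is at most $\eps/2$. Since $A_L\in[0,1]$, it suffices to compute $\EE[A_L]$ and $\EE[A_L^2]$ with error at most $\eps L^{-d}/8$. By Proposition \ref{prop:series} with $r=1,2$, this again requires only $N\lesssim\ell$.
\end{proof}

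\begin{remark}\label{rem:bits}
The result does not rely on long numbers. Suppose that $a$ takes finitely many rational values with rational probabilities. A table entry is a sum of products of $O(k)$ moments, dyadic rationals, and integrals over cells of polynomials of degree at most two in each variable. The entries therefore have a common denominator. This denominator and the numerators have length polynomial in $k$ and $\log(L/h)$, and the same is true of the coefficients in \eqref{gamma}. So \eqref{cost} also bounds the number of bit operations, with $C$ now depending on the law.
\end{remark}

\section{Finite volumes and discontinuous coefficients}\label{sec:reg}

It remains to prove Theorem \ref{thm:err}. For the lattice model, Gloria, Neukamm and Otto \cite{gno} proved the bound $|\EE[A_L]-\xi\cdot\bar a\xi|\lesssim L^{-d}\log^dL$, which is more than we need. For the checkerboard model, the theorem is a consequence of the next two lemmas.

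\begin{lemma}
There is $\sigma>0$ such that $|\EE[A_L]-\xi\cdot\bar a\xi|\lesssim L^{-\sigma}$.
\end{lemma}

\begin{proof}
For a union $U$ of unit cubes, let
\[
\mu(U):=\min_{v\in\xi\cdot x+H^1_0(U)}\int_U\nabla v\cdot a\nabla v,\qquad\mu^*(U):=\max_{v\in H^1(U)}\int_U\big(2\,\bar a\xi\cdot\nabla v-\nabla v\cdot a\nabla v\big).
\]
Both quantities are subadditive under partitions and at most $C|U|$. We use the algebraic convergence of these energies \cite[Chapter 2]{akm}: there is $\sigma'=\sigma'(d,\lambda)>0$ such that, for $U=[0,3^j)^d$,
\[
\max\big\{\EE[\mu(U)],\ \EE[\mu^*(U)]\big\}\le|U|\,\big(\xi\cdot\bar a\xi+C3^{-j\sigma'}\big).
\]
Now let $U=[0,L)^d$. We tile it by cubes of side $3^j\in(\sqrt L/3,\sqrt L\,]$, and cover the remaining volume, which is $O(L^{d-1/2})$, by unit cubes. This shows that $\EE[\mu(U)]$ and $\EE[\mu^*(U)]$ are at most $L^d(\xi\cdot\bar a\xi+CL^{-\sigma})$, with $\sigma:=\min\{\sigma',1\}/2$.

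Functions in $H_0^1(U)$ extend periodically, so $L^dA_L\le\mu(U)$. Testing $\mu^*(U)$ with $v=\xi\cdot x+u$, where $u$ is the minimiser in \eqref{AL}, gives $\mu^*(U)\ge L^d(2\,\xi\cdot\bar a\xi-A_L)$. The claim follows by taking expectations.
\end{proof}

\begin{lemma}
There is $\sigma>0$ such that $0\le A_{L,h}-A_L\lesssim h^\sigma$, almost surely.
\end{lemma}

\begin{proof}
In this proof, $\|\cdot\|_p$ is the $L^p$--norm for the normalised measure on $\TT$. Let $u$ and $u_h$ be the two minimisers. The energy functional is its own dual, so Galerkin orthogonality gives, as in \cite[\S3]{tsgu},
\begin{equation}\label{galerkin}
0\le A_{L,h}-A_L=L^{-d}\big\langle\nabla(u-u_h),a\nabla(u-u_h)\big\rangle\le\min_{v\in V_h}\|\nabla(u-v)\|_2^2 .
\end{equation}

We next recall Meyers' argument \cite{meyers}. Let $F:=\xi+\nabla u$ and let $\Gamma$ be the orthogonal projection onto gradients. Then $\Gamma(aF)=0$, and so $F=\xi+\Gamma((I-a)F)$. The operator $\Gamma$ is bounded on $L^4$, with a norm independent of $L$, and has norm $1$ on $L^2$. By interpolation, there is $p=p(d,\lambda)>2$ with $(1-\lambda)\|\Gamma\|_{L^p\to L^p}\le1-\lambda/2$. Hence $\|F\|_p\lesssim1$.

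For $|y|\le1$, put $F_y:=F(\cdot+y)$ and $a_y:=a(\cdot+y)$. The field $F_y-F$ is a gradient, so it is orthogonal to $aF$ and to $a_yF_y$. This gives
\[
\big\langle F_y-F,\,a_y(F_y-F)\big\rangle=\big\langle F_y-F,\,(a-a_y)F\big\rangle .
\]
By A1, $a-a_y$ is supported on a fraction $O(|y|)$ of $\TT$. With $\sigma:=1/2-1/p$, H\"older's inequality yields
\[
\|F_y-F\|_2\le\lambda^{-1}\|(a-a_y)F\|_2\lesssim|y|^{\sigma}.
\]

Let $\tilde u$ be a mollification of $u$ at scale $\sqrt h$. Then $\|\nabla(u-\tilde u)\|_2\lesssim h^{\sigma/2}$ and $\|\nabla^2\tilde u\|_2\lesssim h^{-1/2}$. By the standard approximation property of $V_h$ \cite{bs}, there is $v\in V_h$ with $\|\nabla(\tilde u-v)\|_2\lesssim h\,\|\nabla^2\tilde u\|_2\lesssim h^{1/2}$. Inserting this $v$ in \eqref{galerkin} completes the proof.
\end{proof}

\section{Conclusions and Further Work}

The cost $\eps^{-2}$ of computing homogenised coefficients is due to sampling and is not intrinsic to the problem. For independent, uniformly elliptic coefficients with a known law, we obtained a deterministic algorithm of cost $\eps^{-o(1)}$, in every dimension and at every contrast. It describes the coefficient on each level by a different finite truncation, and passes between levels without error. The result is asymptotic. The constants are very large, we have not implemented the algorithm, and we do not claim that it competes with sampling at practical tolerances.

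Several questions remain. We have not tried to optimise the exponent $1-1/(2d+1)$, and we do not know whether a cost polynomial in $\log(1/\eps)$ is possible. The proof uses independence in Lemma \ref{lem:refine} and Proposition \ref{prop:rec}, and uniform ellipticity in Proposition \ref{prop:series}. It therefore does not cover percolation clusters, or the correlated log--normal fields of groundwater flow modelling.

\end{document}
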